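\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thmin}{Theorem}
\renewcommand{\thethmin}{\Alph{thmin}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\Ss}{\mathbb S}
\newcommand{\FF}{\mathcal F}
\newcommand{\PP}{\mathcal P}
\newcommand{\TT}{\mathcal T}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{On the path components and homotopy groups of the space of codimension one foliations on a closed $3$-manifold}
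\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the degrees in which the inclusion of the space of smooth codimension one foliations of a closed oriented $3$-manifold into the space of plane fields is injective on homotopy. It is injective in degree $0$: two foliations which are homotopic as plane fields are joined by a path of smooth foliations. The proof goes through the path-connectedness of the space of smooth $\Z^d$-actions on the interval, which we establish. In every positive degree, the kernel is infinitely generated. Thus the parametric $h$-principle for foliations is false.
\end{abstract}

\tableofcontents
\bigskip

Let $M$ be a closed connected oriented $3$-manifold. We denote by $\PP(M)$ the space of transversely oriented plane fields on $M$, by $\FF(M)$ the subspace of those tangent to a foliation, and by $\iota$ the inclusion. Smooth means $C^\infty$, and all spaces of smooth objects carry the $C^\infty$ topology.

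By theorems of J.~Wood \cite{Wo} and W.~Thurston \cite{Th2}, every path component of $\PP(M)$ contains a foliation. For overtwisted contact structures, Y.~Eliashberg \cite{El} proved a full parametric $h$-principle. Motivated by this, H.~Eynard-Bontemps \cite{Ey2} asked whether $\iota$ is a weak homotopy equivalence. Building on work of A.~Larcanch\'e \cite{La}, she proved that $\iota$ induces a bijection between \emph{connected} components. She also obtained surjectivity on $\pi_k$ for $k\geq1$, with a complete proof for $k=1$ and a sketch in general. Injectivity was left open in every degree. In degree $0$, smooth foliations homotopic as plane fields were known to be joined by paths of $C^1$ foliations \cite{Ey1}, but not by paths of smooth ones. We settle the question of injectivity in all degrees.

\begin{thmin}\label{t:A}
Every path in $\PP(M)$ with endpoints in $\FF(M)$ is homotopic, with fixed endpoints, to a path in $\FF(M)$. In particular, $\iota$ induces a bijection between path components.
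\end{thmin}

\begin{thmin}\label{t:B}
For every $\tau\in\FF(M)$ and every $k\geq1$, the kernel of
$$\iota_*:\pi_k(\FF(M),\tau)\to\pi_k(\PP(M),\tau)$$
maps onto free abelian groups of arbitrarily large rank. In particular, $\iota$ is never a weak homotopy equivalence.
\end{thmin}

What stands between \cite{Ey2} and Theorem \ref{t:A} is a problem about commuting diffeomorphisms, which arise as holonomies of torus leaves. The space of smooth $\Z^d$-actions on a segment is connected, by a theorem of C.~Bonatti and Eynard-Bontemps \cite{BE}. Path-connectedness was proved in class $C^1$ by A.~Navas \cite{Na}, and in class $C^{1+\mathrm{ac}}$ by Eynard-Bontemps and Navas \cite{EN}, who record the smooth case as open. We prove it in the following form. All actions preserve orientation, and a \emph{gap} of an action is a component of the complement of its set of common fixed points.

\begin{thmin}\label{t:C}
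Every smooth action $\rho_0$ of $\Z^d$ on a segment $I$ is the origin of a continuous path $(\rho_t)_{t\in[0,1]}$ of smooth actions, all with the same common fixed points, such that:
\begin{itemize}
\item on each gap, $\rho_t=k_t\rho_0k_t^{-1}$ for a smooth isotopy $(k_t)$ of the open gap, with $k_0=\id$;
\item the generators of $\rho_1$ are the time-one maps of smooth vector fields $X_1,\dots,X_d$ on $I$, which on each gap are constant multiples of one nonvanishing vector field.
\end{itemize}
In particular, the space of smooth $\Z^d$-actions on $I$ is path-connected.
\end{thmin}

The last assertion follows from the others by replacing $X_i$ with $sX_i$ and letting $s$ go to $0$. We make no claim about \emph{local} path-connectedness, for actions or for foliations.

\subsection*{Outline of the proofs}

\paragraph{Commuting diffeomorphisms (Section \ref{s:actions}).} On a gap, a generator $f$ is the time-one map of a vector field, but this field need not be smooth at the endpoints \cite{Se}. Moreover, there may be infinitely many gaps, so all estimates have to be uniform.

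\emph{Step 1}. We construct a \emph{smooth} vector field $Y$ whose time-one map agrees with $f$ up to an error smaller than every power of $|f-\id|$. The construction is in the spirit of Takens' normal forms \cite{Ta} and of averaging for maps close to the identity \cite{Ne}.

\emph{Step 2}. In the time coordinate of $Y$, all generators are translations up to errors of the same kind. Szekeres' classical construction \cite{Sz} gives a conjugacy $H$ to true translations, whose derivatives are bounded independently of the gap.

\emph{Step 3}. The difference $H-\id$ is not as small as these errors, but it is invariant under the translations up to such errors. This is a \emph{linear} condition, so it holds all along the segment from $H$ to $\id$, and this segment gives the path. Interpolation of conjugacies is also the method of \cite{Na,EN}, where it is applied to logarithmic derivatives in the original coordinate and does not go beyond class $C^2$. Here it is the coordinate of Step 1 that gives control of all derivatives.

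\paragraph{Paths of foliations (Section \ref{s:neat}).} We use Theorem \ref{t:C} to deform any foliation to one which is \emph{neat} in the sense of \cite{Ey2}. For neat foliations, Theorem \ref{t:A} is proved in that article.

\paragraph{Higher homotopy groups (Sections \ref{s:count} and \ref{s:spheres}).} On each side of an isolated torus leaf, the neighbouring leaves spiral with a certain slope. The difference between the two slopes is an angle. These angles add up when tori merge, and a torus can disappear only if its angle is zero. Summing over the torus leaves in a given isotopy class, we get a continuous map from $\FF(M)$ to a circle. One may think of it as a one-parameter analogue of Fuller's index for periodic orbits \cite{Fu}. An explicit loop supported near a knotted closed transversal has nonzero degree, and changing the knot gives infinitely many independent loops.

For $k\geq2$, we move the closed transversal in a family parametrized by $\T^{k-1}$, and we weight the count by a cohomology class of the space of embedded tori. These families come from rotating the successive stages of a satellite knot, as in the work of A.~Hatcher \cite{Ha} and R.~Budney \cite{Bu} on spaces of knots. The proof of Theorem \ref{t:B} does not use Theorems \ref{t:A} and \ref{t:C}.

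\section{From commuting diffeomorphisms to commuting vector fields}\label{s:actions}

In this section we prove Theorem \ref{t:C}. We write $R=C^\infty(I)$, identify vector fields on $I$ with elements of $R$, and denote the time-one map of $Y$ by $\exp Y$. We recall the following classical result.

\begin{theorem}[Szekeres \cite{Sz}, Kopell \cite{Ko}; see also \cite{Se}]\label{t:SK}
A smooth diffeomorphism $f$ of $[0,1)$ without fixed point in $(0,1)$ is the time-one map of a unique $C^1$ vector field. This field is smooth and nonvanishing on $(0,1)$, and its flow contains every smooth diffeomorphism commuting with $f$. In particular, such a diffeomorphism is the identity if it fixes a point of $(0,1)$. The same holds for germs at $0$.
\end{theorem}

\subsection{An approximate logarithm}

\begin{lemma}\label{l:log}
Let $f$ be a smooth orientation preserving diffeomorphism of $I$. Set $\delta=f-\id$ and $\delta^\infty R=\bigcap_n\delta^nR$. There is a vector field $Y=u\delta$, with $u\in R$ positive, such that:
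\begin{enumerate}
\item $\exp Y-f\in\delta^\infty R$;
\item for every smooth orientation preserving diffeomorphism $g$ commuting with $f$, one has $g^*Y=vY$ with $v\in R$ positive and $(v-1)Y\in\delta^\infty R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z=a\delta$ with $a\in R$, and let $\phi^s$ be its flow. Differentiating in $s$ shows that
$$\delta\circ\phi^s=\delta\cdot\exp\int_0^s(a\delta')\circ\phi^r\,dr.$$
Hence $\phi^s-\id=\int_0^sZ\circ\phi^r\,dr$ belongs to $\delta R$, and $b\circ\phi^s\equiv b\pmod{\delta R}$ for all $b\in R$. Since $Z'\equiv a\delta'\pmod{\delta R}$, we get
$$\delta\circ\phi^s\equiv\delta e^{sa\delta'}\pmod{\delta^2R},\qquad D\phi^s\equiv e^{sa\delta'}\pmod{\delta R}.$$
In these congruences the quotients are smooth in $s$, and in any parameter on which $a$ depends smoothly. Now let $n\geq1$ and $b\in R$, and let $\phi_t^s$ be the flow of $Z+t\delta^nb$. The variation of constants formula reads $\partial_t\phi^1_t=\int_0^1(D\phi_t^{1-s}\cdot\delta^nb)\circ\phi_t^s\,ds$. Integrating in $t$ gives
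\begin{equation}\label{e:var}
\exp(Z+\delta^nb)-\exp Z\equiv\delta^nb\int_0^1\!\!\int_0^1e^{(1+(n-1)s)(a+t\delta^{n-1}b)\delta'}\,ds\,dt\pmod{\delta^{n+1}R}.
\end{equation}
The double integral is a positive element of $R$. For $n\geq2$, it is congruent modulo $\delta R$ to the positive function $\int_0^1e^{(1+(n-1)s)a\delta'}ds$, which does not depend on $b$.

Let $u_1=\log(1+\delta')/\delta'$, with value $1$ where $\delta'=0$. This function is smooth and positive. By \eqref{e:var} with $Z=0$ and $n=1$, we have $\exp(u_1\delta)-f\in\delta^2R$. Using \eqref{e:var} for $n\geq2$, we then find $u_2,u_3,\ldots\in R$ such that $Y_n=\sum_{j\leq n}u_j\delta^j$ satisfies $\exp Y_n-f\in\delta^{n+1}R$.

By Borel's lemma, there is a smooth function $U(x,y)$ on $I\times\R$ with Taylor series $\sum_ju_j(x)y^{j-1}$ along $y=0$. After multiplying $U-u_1$ by a cut-off function of $y$, we may assume that $U>0$. Set $u(x)=U(x,\delta(x))$ and $Y=u\delta$. Then $Y-Y_n\in\delta^{n+1}R$ for all $n$, and \eqref{e:var} gives the first assertion.

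If $g$ commutes with $f$, then $\delta\circ g=g\circ f-g=\delta\int_0^1Dg\circ(\id+t\delta)\,dt$ is a positive smooth multiple of $\delta$. So $g^*Y=(Y\circ g)/Dg$ is a positive smooth multiple of $Y$. For the same reason, $\exp(g^*Y)=g^{-1}\circ\exp Y\circ g$ is congruent to $g^{-1}fg=f$, and thus to $\exp Y$, modulo $\delta^\infty R$. If $g^*Y-Y=\delta^nb$, it follows from \eqref{e:var} and the positivity of the double integral that $\delta^nb\in\delta^{n+1}R$. By induction, $g^*Y-Y\in\delta^\infty R$.
\end{proof}

\subsection{Estimates in the time coordinate}

Fix an action $\rho_0$. Let $\Fix$ be its set of common fixed points, and $\mathcal S$ the finite set made of the generators and their inverses. Choose once and for all a vector field as in Lemma \ref{l:log} for each element of $\mathcal S$.

Let $\Delta$ be a gap. Suppose that an element of the group fixes $x\in\Delta$. Some generator moves $x$, and by Theorem \ref{t:SK} our element is the identity on the interval around $x$ on which this generator has no fixed point. Its fixed set in $\Delta$ is thus open and closed, so it is all of $\Delta$. Consequently the restrictions to $\Delta$ of the elements of $\mathcal S$ are totally ordered. We call $f$ a largest one, so that
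$$f>\id\qquad\text{and}\qquad f^{-1}\leq g\leq f\qquad\text{on $\Delta$, for all }g\in\mathcal S.$$
Let $Y=u\delta$ be the field chosen for $f$. It is positive on $\Delta$. Let $P:\R\to\Delta$ be one of its integral curves, and set
$$w=DP=Y\circ P,\qquad F=P^{-1}fP,\qquad G=P^{-1}gP\quad(g\in\mathcal S).$$
All these objects depend on $\Delta$. \emph{The constants below do not}, because there are only finitely many possibilities for $f$, $g$ and $Y$. They are also independent of the parameter $t$ introduced later.

\begin{definition}
A smooth function $e$ on $\R$, depending on these data, is \emph{bounded} if $|D^ke|\leq C_k$ for all $k\geq0$. It is \emph{negligible} if $|D^ke|\leq C_{k,n}w^n$ for all $k,n\geq0$.
\end{definition}

For $b\in R$ we have $D(b\circ P)=(Yb')\circ P$, so $b\circ P$ is bounded. Also $D\log w=Y'\circ P$, whence
\begin{equation}\label{e:w}
|D^k(w^m)|\leq C_{k,m}w^m\quad(m\in\Z),\qquad w(s+r)\leq e^{C|r|}w(s).
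\end{equation}
So negligible functions are stable under multiplication by bounded functions and by $w^{\pm1}$. If $b\in\delta^\infty R$, then $b\circ P$ is negligible.

\begin{lemma}\label{l:rules}
Let $\Phi,\Psi:\R\to\R$ be such that $\Phi-\id$ and $\Psi-\id$ are bounded.
\begin{enumerate}
\item If $\Phi-\Psi$ is negligible and $DL$ is bounded, then $L\circ\Phi-L\circ\Psi$ is negligible.
\item $\Phi-\Psi$ is negligible if and only if $P\circ\Phi-P\circ\Psi$ is.
\item Let $b$ be a function on $I$ which vanishes on $\Fix$, and such that $b\circ P$ is smooth and negligible on the gaps. Then $b$ is smooth on $I$ and flat on $\Fix$, and its $C^k$ norms are controlled by the constants $C_{k,n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first point, write $L\circ\Phi-L\circ\Psi=(\Phi-\Psi)\int_0^1DL\circ(\Psi+t(\Phi-\Psi))\,dt$. For $L=P$, the integral has the form $wm$ with $m$ and $1/m$ bounded, because $w(s+r)=w(s)\exp\int_0^rY'(P(s+\sigma))\,d\sigma$. This gives the second point.

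Finally, $(D^kb)\circ P=(w^{-1}D)^k(b\circ P)$ is $O(w^2)$, and $Y\leq C\,\dist(\cdot,\partial\Delta)$ on $\Delta$. So $|D^kb|\leq C_k\,\dist(\cdot,\Fix)^2$ outside $\Fix$. Each $D^kb$, extended by zero, is therefore differentiable with zero derivative at the points of $\Fix$.
\end{proof}

We denote by $T_\alpha$ the translation $s\mapsto s+\alpha$.

\begin{proposition}\label{p:H}
There is a diffeomorphism $H$ of $\R$, with $H-\id$ bounded and $DH\geq1/C$, having the following property. For every $g\in\mathcal S$ there is $\alpha\in[-1,1]$ such that $H\circ G=H+\alpha$ and $G-T_\alpha$ is negligible.
\end{proposition}

\begin{proof}
\textbf{First estimates.} For $x\in\Delta$ and $y\in[x,f(x)]$, we have
$$\delta(y)=(f(x)-y)+(f(y)-f(x))\geq\min(1,\min Df)\,\delta(x).$$
Hence the time $\int_x^{f(x)}dy/Y(y)$ is at most $C$. Since $F^{-1}\leq G\leq F$, this gives $|G(s)-s|\leq C$. With the notation of Lemma \ref{l:log}, $DG=(1/v)\circ P$. So $DG-1$ and $\log DG$ are negligible, and $G-\id$ is bounded. This applies in particular to $F$. As $P\circ F-P\circ T_1=(f-\exp Y)\circ P$ is negligible, so is $e=F-T_1$, by Lemma \ref{l:rules}.

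\smallskip\noindent\textbf{The conjugacy.} For $x=P(s)$ we have $w(F^i(s))\leq C\,(f^{i+1}(x)-f^i(x))$. Therefore
\begin{equation}\label{e:sum}
\sum_{i\geq j}w(F^i(s))\leq C\,(\sup\Delta-f^j(x))\leq C|I|.
\end{equation}
The identity $\log DF^j=\sum_{i<j}(\log DF)\circ F^i$ shows that $|\log DF^j|\leq C$ for all $j\geq0$. Suppose that $DF^i,\dots,D^kF^i$ are bounded in absolute value independently of $i$. By the chain rule, $|D^k((\log DF)\circ F^i)|\leq C_k\,w\circ F^i$. By \eqref{e:sum}, $D^k\log DF^j$, and then $D^{k+1}F^j$, are bounded independently of $j$. So this holds at every order, and $|D^k(e\circ F^i)|\leq C_k\,w\circ F^i$ for all $k$. It follows that
$$H=\lim_{j\to+\infty}(F^j-j)=\id+\sum_{i\geq0}e\circ F^i$$
converges locally uniformly with all its derivatives, that $H-\id$ is bounded, and that $DH\geq1/C$. Clearly $H\circ F=H+1$.

Since $\int_\R w=|\Delta|$, the function $DG-1$ is integrable. So $G(s)-s$ has a limit $\alpha$ as $s\to+\infty$, and
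$$H\circ G=\lim_{j\to+\infty}(G\circ F^j-j)=H+\alpha.$$
The inequalities $F^{-1}\leq G\leq F$ give $|\alpha|\leq1$.

\smallskip\noindent\textbf{Comparison of $G$ with $T_\alpha$.} We already know that $DG-1$ is negligible, so only the values of $G-T_\alpha$ remain to be estimated. Fix $n$ and $s_0$, and set $\beta=G(s_0)-s_0$. Write $O$ for any quantity of size at most $C_nw(s_0)^n$. Recall that $|\beta|\leq C$. For $|s-s_0|\leq|\beta|+1$, we have $F(s)=s+1+O$ and $G(s)=s+\beta+O$, by \eqref{e:w}. Since $DH$ is bounded, the function $h=H-\id$ satisfies there
$$h(s+1)-h(s)=O,\qquad h(s+\beta)-h(s)=\alpha-\beta+O.$$
The identity
$$\int_{s_0}^{s_0+1}\big(h(s+\beta)-h(s)\big)\,ds=\int_{s_0}^{s_0+\beta}\big(h(s+1)-h(s)\big)\,ds$$
then shows that $\alpha-\beta=O$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{t:C}}

On each gap, and for $t\in[0,1]$, set
$$H_t=(1-t)H+t\,\id,\qquad G_t=H_t^{-1}\circ T_\alpha\circ H_t,\qquad g_t=P\circ G_t\circ P^{-1}.$$
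Extend $g_t$ by the identity on $\Fix$. The maps $g_t$ commute and $g_0=g$. On the gap, $g_t=k_tgk_t^{-1}$ with $k_t=PH_t^{-1}HP^{-1}$.

\smallskip\noindent\textbf{Regularity of the path.} Both $H_t-\id$ and $H_t^{-1}-\id$ are bounded, and
$$H_t\circ G_t-H_t\circ T_\alpha=H_t+\alpha-H_t\circ T_\alpha=(1-t)\,(H\circ G-H\circ T_\alpha).$$
The right hand side is negligible by Proposition \ref{p:H} and Lemma \ref{l:rules}. Composing with $H_t^{-1}$, we see that $G_t-T_\alpha$ is negligible. Hence so are $G_t-G$ and $(g_t-g)\circ P$.

By the last point of Lemma \ref{l:rules}, $g_t$ is smooth on $I$, has the same jet as $g$ on $\Fix$, and is bounded in every $C^k$ norm independently of $t$. In particular it is a diffeomorphism. For each $x$, the map $t\mapsto g_t(x)$ is continuous. By the Arzel\`a--Ascoli theorem, $t\mapsto g_t$ is continuous in the $C^\infty$ topology. This defines the path $\rho_t$.

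\smallskip\noindent\textbf{The final action.} Let $X$ be the vector field equal to $\alpha Y$ on each gap and to $0$ on $\Fix$. Its time-one map is $g_1$, and we have to check that it is smooth.

At an isolated point of $\Fix$, the field $X$ is smooth on each side. Its one-sided Taylor series have the same formal time-one map, namely the Taylor series of $g_1$. A formal vector field $\lambda x+c_2x^2+\cdots$ is determined by its time-one map: the linear part of this map is $e^\lambda x$, and its coefficient of order $n$ is $c_n\int_0^1e^{(1+(n-1)s)\lambda}ds$ plus a function of the preceding coefficients. So the two series agree.

Thus $X$ is smooth outside the closed set $A$ of nonisolated points of $\Fix$. The finitely many fields $Y$ are flat on $A$, and $|\alpha|\leq1$. So $|D^kX|\leq C_k\,\dist(\cdot,A)^2$ outside $A$, and $X$ is smooth on $I$.\qed

\section{Deforming foliations to neat ones}\label{s:neat}

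We now prove Theorem \ref{t:A}. A leaf which meets no closed transversal is a torus \cite{No,Go}. As in \cite{Ey2}, we call it a \emph{Novikov torus}. A foliation is \emph{neat} if each of its Novikov tori is the level $z=0$ of a neighbourhood $\T^2\times[-\eps,\eps]$ in which the foliation has the equation
$$dz=u(z)\,\omega_\pm\qquad\text{for }\pm z\geq0.$$
Here $u$ is a smooth function vanishing only at $0$, and $\omega_\pm$ are nonzero constant $1$-forms on $\T^2$.

\begin{theorem}[{\cite[Corollary D$'$]{Ey2}}]\label{t:neat}
A path of plane fields on $M$ whose endpoints are neat foliations is homotopic, with fixed endpoints, to a path of neat foliations.
\end{theorem}

We will prove the following.

\begin{proposition}\label{p:neat}
Every foliation on $M$ is joined to a neat foliation by a path in $\FF(M)$.
\end{proposition}

Theorem \ref{t:A} follows: prolong the given path at both ends by Proposition \ref{p:neat}, and apply Theorem \ref{t:neat}.

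\subsection{Novikov stacks}\label{ss:stacks}

The Novikov tori of a foliation $\tau$ are contained in finitely many disjoint saturated sets $\T^2\times J$, where $J$ is a segment or a point and $\tau$ is transverse to the second factor (see \cite{Th1,BF} and \cite[Section 4]{Ey2}). These sets are called \emph{stacks}. We may assume that each of them contains a Novikov torus. We extend them to disjoint open products $\T^2\times J^+$, whose fibres $\{\cdot\}\times J^+$ are positively transverse to $\tau$.

A compact leaf contained in $\T^2\times J^+$ is an embedded connected covering of $\T^2$, hence a graph. Two such graphs bound a region which a positive transversal can enter only through the first and leave only through the second. So all these graphs are Novikov tori, and they lie in the stack. In particular, the boundary leaves of the stack are Novikov tori.

The holonomy on the fibre over $0$ is a pair $(f,g)$ of commuting germs of diffeomorphisms along $J$, preserving $J$. Their common fixed points correspond to the graphs above, so they lie in $J$. Lifting paths of $\T^2$ to the leaves shows that the holonomy determines the germ of $\tau$ along the stack, up to a fibred diffeomorphism.

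\begin{lemma}\label{l:local}
For each stack, let $J'\subset J^+$ be a segment containing $J$ in its interior, and let $U$ be the union of the sets $\T^2\times J'$. There is a compact set $Q$, disjoint from the stacks, with the following property. If a foliation $\tau'$ is transverse to the fibres of $U$ and sufficiently $C^0$-close to $\tau$ on $Q$, then every Novikov torus of $\tau'$ is a graph contained in $U$.
\end{lemma}

\begin{proof}
Cover the complement of the interior of $U$ by finitely many solid tori $\D^2\times\Ss^1$ whose circles are transverse to $\tau$, each meeting this complement. They miss the boundary leaves of the stacks, and hence the stacks. Let $Q$ be their union. The circles remain transverse to $\tau'$, so the Novikov tori of $\tau'$ avoid $Q$ and lie in $U$.
\end{proof}

Finally, suppose that a torus leaf corresponds to a common fixed point $b$ which is isolated on one side, say on the right. Then $f$ or $g$ has no fixed point just to the right of $b$. Indeed, if $f$ fixes a point $x>b$ close to $b$, then one of $g^{\pm1}$ moves $x$ to the left, and its iterates converge to a common fixed point, which must be $b$. So $g$ has no fixed point in $(b,x]$. By Theorem \ref{t:SK}, the holonomy on this side of the leaf has the form
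\begin{equation}\label{e:side}
\gamma\longmapsto\exp(\omega(\gamma)X),\qquad\omega\in H^1(\T^2;\R)\setminus\{0\},
\end{equation}
where $X$ is smooth and nonvanishing to the right of $b$. The class $\omega$ is intrinsically defined up to a factor.

\subsection{Proof of Proposition \ref{p:neat}}

Fix $U$ and $Q$ as in Lemma \ref{l:local}. We treat each stack $\T^2\times J$, $J=[a,b]$, separately. All deformations will be transverse to the fibres and supported in the interior of $U\setminus Q$.

\smallskip\noindent\textbf{Deformation of the holonomy.} Apply \eqref{e:side} to the right of $b$, and extend $X$ to a smooth vector field on $(b,b+1]$ vanishing only at $b+1$. Do the same to the left of $a$. The holonomy is then the germ along $J$ of a smooth action $\rho_0$ on $I=[a-1,b+1]$, whose gaps include $(a-1,a)$ and $(b,b+1)$.

Let $\rho_t$ be the path given by Theorem \ref{t:C}. On these two outer gaps, multiply the time-dependent vector field generating $k_t$ by a cut-off function, equal to $1$ near $J$ and to $0$ at distance more than $\eps$ from $J$. The resulting isotopy $k'_t$ coincides with $k_t$ on a neighbourhood of $J$ which does not depend on $t$. Define $\rho'_t$ to be $\rho_t$ on $J$ and $k'_t\rho_0(k'_t)^{-1}$ on the outer gaps.

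This is a continuous path of smooth actions with the same common fixed points as $\rho_0$, and with the same germ along $J$ as $\rho_t$. For each $\gamma\in\Z^2$, the maps $\rho'_t(\gamma)$ and $\rho_0(\gamma)$ agree outside a neighbourhood of $J$ which shrinks to $J$ as $\eps\to0$.

\smallskip\noindent\textbf{Realization by foliations} (compare \cite{BH}). Let $\lambda\geq0$ be a compactly supported smooth function on $\R^2$, with $\lambda(0)=1$, whose integer translates form a partition of unity. Set
$$D_t(y,x)=\sum_{\gamma\in\Z^2}\lambda(y-\gamma)\,\rho'_t(\gamma)(x),\qquad(y,x)\in\R^2\times I.$$
Each $D_t(y,\cdot)$ is a diffeomorphism of $I$ preserving $J$. Moreover $D_t(0,\cdot)=\id$ and $D_t(y+\gamma,x)=D_t(y,\rho'_t(\gamma)x)$. The graphs of the functions $D_t(\cdot,x)$ therefore project to a foliation $\sigma_t$ of $\T^2\times I$ with holonomy $\rho'_t$, which depends continuously on $t$.

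Near $\T^2\times J$, the foliation $\sigma_0$ does not depend on $\eps$ and is conjugate to $\tau$ by a fibred diffeomorphism. Only finitely many $\gamma$ contribute to $D_t$ over $[0,1]^2$. So, for $\eps$ small, $\sigma_t=\sigma_0$ outside an arbitrarily small neighbourhood of $\T^2\times J$, and we can transplant this path to $M$. The foliation we reach has, in suitable fibred coordinates near the stack, the equation
$$dz=\eta(z),\qquad\eta(z)=X_1(z)\,dy_1+X_2(z)\,dy_2,$$
since both sides of this identification have the same holonomy along $J$.

\smallskip\noindent\textbf{Reduction to a single torus.} An equation of this form is integrable if and only if $\eta(z)\wedge\eta'(z)=0$ for all $z$. To the left and to the right of $J$, the form $\eta(z)$ is a positive multiple of a nonzero constant form, which we call $\omega_-$ and $\omega_+$ respectively.

Take a segment $[a',b']$ slightly larger than $J$ on both sides. Choose smooth functions $\chi$ and $\beta$ with values in $[0,1]$ and support close to $[a',b']$, such that $\chi^{-1}(1)=[a',b']$, $\beta=0$ for $z\leq a'$, and $\beta>0$ on $(a',b']$. Deform $\eta$ first through $(1-t\chi)\eta$ and then through $(1-\chi)\eta+t\beta\omega_+$, for $t\in[0,1]$. The integrability condition holds throughout. The last form vanishes only at $a'$, where it is flat. It is a multiple of $\omega_-$ on the left of $a'$ and of $\omega_+$ on the right.

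The only compact leaf of the final foliation contained in $\T^2\times J'$ is thus the level $z=a'$, and near it the foliation has the required equation. By Lemma \ref{l:local}, this foliation is neat.\qed

\section{Counting torus leaves in families}\label{s:count}

In this section we construct the invariants used for Theorem \ref{t:B}. We fix a knot contained in a ball of $M$, and coorient the boundary of a tubular neighbourhood outwards. Let $\TT$ be the space of all cooriented embedded tori isotopic to this one. For $\tau\in\FF(M)$, let $Z(\tau)\subset\TT$ be the set of leaves of $\tau$ which belong to $\TT$. They separate $M$, so they are Novikov tori.

For $T\in\TT$, the meridian and the longitude generate the kernels of the maps from $H_1(T;\Z)$ to the homology of the two sides of $T$. If we require their intersection number to be $1$, they form a basis which is well defined up to an overall sign. The projective line of $H^1(T;\R)$ is thereby identified with $\R P^1$, which we identify once and for all with $\R/\Z$. If a leaf $T\in Z(\tau)$ is isolated among compact leaves on its positive or negative side, the line spanned by the class $\omega$ of \eqref{e:side} defines a \emph{slope} $\theta^+(T)$ or $\theta^-(T)$ in $\R/\Z$.

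\subsection{Slopes and traces}

Fix a foliation $\tau_0$, and keep those of its stacks whose tori belong to $\TT$. Choose the segments $J'$ of Lemma \ref{l:local} so small that the compositions of $f^{\pm1}$ and $g^{\pm1}$ used below, which have bounded length, are defined on $J'$ and commute there. This is possible because $J$ is invariant. It remains true for the holonomy of any foliation $\tau$ close to $\tau_0$, and the endpoints of $J'$ are still not common fixed points.

By Lemma \ref{l:local}, the set $Z(\tau)$ is then identified with the set of common fixed points of the holonomy of $\tau$ in the disjoint union of the segments $J'$. The leaf depends continuously on $\tau$ and on the fixed point. We call this description a \emph{chart}.

\begin{lemma}\label{l:slope}
In a chart, there is a continuous function $\theta(\tau,x)\in\R/\Z$, defined when $x\in J'$ is not a common fixed point, which is locally constant in $x$. On an interval without common fixed points whose lower (resp.\ upper) endpoint corresponds to a leaf $T\in Z(\tau)$, it equals $\theta^+(T)$ (resp.\ $\theta^-(T)$).
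\end{lemma}

\begin{proof}
Say that $f$ \emph{dominates} at $x$ if $g(x)$ lies strictly between $f^{-2}(x)$ and $f^2(x)$, and similarly for $g$. This is an open condition, and by commutation it is unchanged if $f$ or $g$ is replaced by its inverse. After such replacements and an exchange of $f$ and $g$, we have $x\leq g(x)\leq f(x)$ and $x<f(x)$. So at least one of the two maps dominates.

Suppose that $f$ does. Consider the union of a fixed large number of fundamental intervals of $f$ on each side of $x$. Its quotient by $f$ is a circle, on which $g$ induces a homeomorphism. An invariant probability measure for this homeomorphism lifts to a measure $\mu$ which is invariant under $f$ and $g$ on our interval. Define $\theta(\tau,x)$ to be the line spanned by the class in $H^1(\T^2;\R)$ with coordinates
$$\Big(\int_x^{f(x)}d\mu\,,\ \int_x^{g(x)}d\mu\Big),$$
where the integrals are signed masses of half-open intervals. This line is $[1:\alpha]$, where $\alpha$ is the translation number of $g$ relative to $f$. So it is the same for all nonzero invariant measures $\mu$, it is locally constant in $x$, and it is continuous in $(\tau,x)$. If $g$ also dominates, the same measure serves for both constructions, so they agree. For $x$ close to a leaf $T$ as in the statement, we can take $\mu=dx/|X|$ with $X$ as in \eqref{e:side}, and we find the line spanned by $\omega$.
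\end{proof}

Let $\kappa:Z(\tau)\to\Z$ be locally constant. Cut the segments $J'$ of a chart, at points which are not common fixed points, into finitely many segments $[x,y]$ on each of which $\kappa$ takes at most one value $\kappa_{[x,y]}$. We define the \emph{trace} of $\kappa$ by
\begin{equation}\label{e:trace}
\tr_\tau(\kappa)=\sum_{[x,y]}\kappa_{[x,y]}\,\big(\theta(\tau,y)-\theta(\tau,x)\big)\ \in\R/\Z.
\end{equation}
If $[x,y]$ contains no common fixed point, the difference of slopes is zero and the term is omitted.

\begin{lemma}\label{l:trace}
The trace is independent of the subdivision and of the chart, and it is additive in $\kappa$.
\end{lemma}

\begin{proof}
Refining the subdivision does not change the sum. This gives independence of the subdivision, and additivity. Each term of \eqref{e:trace} is associated with a saturated product region, bounded by the first leaf $T'$ and the last leaf $T''$ of $Z(\tau)$ meeting $[x,y]$. The difference of slopes is $\theta^+(T'')-\theta^-(T')$, which depends only on this region.

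Consider the two families of regions given by two charts. The intersection of a region of one family with a region of the other is saturated, and its frontier consists of boundary leaves of these two regions. So it has finitely many components, each of which is a product subregion of both. These components together cover $Z(\tau)$ and refine both families. Hence the two sums agree.
\end{proof}

\subsection{Cohomology classes of families}

Let $K$ be a compact polyhedron and $(\tau_t)_{t\in K}$ a continuous family of foliations. Set
$$\ZZ=\{(t,T)\in K\times\TT:\ T\in Z(\tau_t)\},$$
and let $\pi:\ZZ\to K$ be the projection. The charts show that $\ZZ$ is compact and that the fibres of $\pi$ are homeomorphic to compact subsets of $\R$.

For $O\subset K$ open, let $\mathcal A(O)$ be the ring of locally constant functions $\pi^{-1}(O)\to\Z$, and let $\mathcal C(O)$ be the group of continuous functions $O\to\R/\Z$. For $\kappa\in\mathcal A(O)$, the function $t\mapsto\tr_{\tau_t}(\kappa(t,\cdot))$ is continuous. Indeed, by compactness, the subdivision and the integers used in \eqref{e:trace} for one value of $t$ can be used for all nearby values. We thus have a morphism of sheaves of groups
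$$\tr:\mathcal A\to\mathcal C.$$

Now fix a continuous map $c=(c_1,\dots,c_n):\TT\to(\R/\Z)^n$, with $n\geq0$. On a fibre of $\pi$, each $c_l$ lifts to a real function, and such a lift extends to a neighbourhood of the fibre in $\ZZ$. So there is an open cover $(O_i)$ of $K$ with lifts $c_l^i:\pi^{-1}(O_i)\to\R$. The differences $c_l^j-c_l^i$ form a \v Cech cocycle, whose class $\nu_l\in\check H^1(K;\mathcal A)$ does not depend on the choices. We define
$$\Omega_c\big((\tau_t)\big)=\partial\,\tr(\nu_1\cup\dots\cup\nu_n)\ \in H^{n+1}(K;\Z),$$
where $\partial:\check H^n(K;\mathcal C)\to H^{n+1}(K;\Z)$ is the connecting map associated with $0\to\Z\to\R\to\R/\Z\to0$. For $n=0$ the product is the constant function $1$, and $\Omega_c$ is the class of the map $\tr(1):K\to\R/\Z$.

Every step commutes with pull-back by maps $K'\to K$. Applying this to $K\times[0,1]$ shows that $\Omega_c$ is a homotopy invariant. Applying it to the pinch map of a sphere shows that it defines a homomorphism
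$$\Omega_c:\pi_{n+1}(\FF(M),\tau)\to\Z.$$
We will compute it in the following situation. For a map $\varphi:K\to\R/\Z$, we denote its class in $H^1(K;\Z)$ by $[\varphi]$.

\begin{lemma}\label{l:compute}
Suppose that $\ZZ$ is the disjoint union of two compact sets $K\times Z_0$ and $\ZZ'$, and that $\tau_t$ is independent of $t$ near the leaves of $Z_0$. Suppose also that $c=\bar c\circ\pi$ on $\ZZ'$, for a continuous map $\bar c:K\to(\R/\Z)^n$. Let $\Theta:K\to\R/\Z$ be the trace of the characteristic function of $\ZZ'$. Then
$$\Omega_c\big((\tau_t)\big)=\pm[\bar c_1]\cup\dots\cup[\bar c_n]\cup[\Theta].$$
\end{lemma}

\begin{proof}
If $n=0$, the function $\tr(1)-\Theta$ is constant. If $n\geq1$, use a single lift of $c_l$ on $K\times Z_0$, and use local lifts of $\bar c_l$ on $\ZZ'$. The cocycle representing $\nu_1\cup\dots\cup\nu_n$ is then the characteristic function of $\ZZ'$ times an integral cocycle $z$ on $K$ representing $\pm[\bar c_1]\cup\dots\cup[\bar c_n]$. Its trace is $z\Theta$. Lifting $\Theta$ locally to $\R$ gives $\partial[z\Theta]=\pm[z]\cup[\Theta]$.
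\end{proof}

\section{Essential spheres of foliations}\label{s:spheres}

This section is devoted to Theorem \ref{t:B}. We build a loop of foliations of the solid torus and insert it along families of knotted closed transversals.

\subsection{A loop on the solid torus}\label{ss:loop}

Let $V=\D^2\times\Ss^1$, with polar coordinates $(r,\vartheta)$ on $\D^2$ and angular coordinate $\zeta$ on $\Ss^1$. Choose smooth functions $p,q$ of $r\in[0,1]$ as follows:
\begin{itemize}
\item $p\geq0$, $p=1$ near $0$ and $1$, and $p$ vanishes exactly at $1/3$ and $2/3$, where it is flat;
\item $q=0$ near $0$ and $1$, $q(1/3)=1$ and $q(2/3)=-1$.
\end{itemize}
For $\psi\in[0,2\pi]$, let $\sigma_\psi$ be defined by the form
$$\begin{cases}p\,(\cos\psi\,d\zeta+\sin\psi\,d\vartheta)+q\,dr&\text{for }1/3\leq r\leq2/3,\\ p\,d\zeta+q\,dr&\text{elsewhere.}\end{cases}$$
These forms are smooth, nonsingular and integrable, and $\sigma_{2\pi}=\sigma_0$. The nonsingular integrable forms $(1-t+tp)\,d\zeta+tq\,dr$, $t\in[0,1]$, join the foliation by discs to $\sigma_0$.

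Let $(\ell_s)_{s\in\R/\Z}$ be the loop which follows this path for $s\in[0,1/3]$, runs through the $\sigma_\psi$ for $s\in[1/3,2/3]$, and then returns along the path. It is based at the foliation by discs and is constant near $\partial V$.

For $s\in[1/3,2/3]$, the tori $r=1/3$ and $r=2/3$ are leaves, cooriented outwards and inwards respectively. Apart from these, every point of $V$ lies on a closed transversal of $\ell_s$ contained in a level of $r$, for every $s$. The classes $\omega$ of \eqref{e:side} on the negative and positive sides of the leaf $r=1/3$ are those of
\begin{equation}\label{e:twoslopes}
d\zeta\qquad\text{and}\qquad\cos\psi\,d\zeta+\sin\psi\,d\vartheta.
\end{equation}

We call \emph{tube} of a foliation $\tau$ an embedding $V\to M$ which pulls $\tau$ back to the cooriented foliation by discs. Every closed transversal is the core of a tube, and any of the foliations above can be inserted in a tube.

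\subsection{Families of knotted tubes}

Let $\tau\in\FF(M)$. Its stacks do not cover $M$, so it has a tube. Since Theorem \ref{t:B} depends only on the path component of $\tau$, we may insert $\sigma_{\pi/2}$ in this tube. The circle $\{r=1/2,\ \zeta=0\}$ is then a closed transversal which is unknotted in a ball. Take a tube around it with the standard framing.

By Alexander's theorem, every knot type occurs as a closed braid in this tube, and closed braids are closed transversals. So $\tau$ has a tube $j:V\to M$, contained in a ball, whose core is a hyperbolic noninvertible knot. For instance, we can take the knot $8_{17}$ \cite{Ka}.

Let $\beta:V\to\operatorname{Int}V$ be a tube of the foliation by discs around the closure of the $3$-braid $\sigma_1\sigma_2^{-1}$. This braid is pseudo-Anosov, so the exterior of $\beta(V)$ in $V$ is hyperbolic \cite{Th3}. Set $V_i=j\beta^i(V)$ and $\Sigma_i=\partial V_i$. We regard our ball as a subset of $\Ss^3$, and denote by $E_m$ the exterior of $V_m$ in $\Ss^3$. The JSJ decomposition of $E_m$ is given by the tori $\Sigma_0,\dots,\Sigma_{m-1}$, and its pieces form a chain of $m+1$ hyperbolic manifolds.

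Let $\TT_m$ be the space $\TT$ of Section \ref{s:count} associated with $V_m\subset M$. The negative side of a torus in $\TT_m$ is a solid torus, and its positive side is $E_m\#M$. By uniqueness of the prime and JSJ decompositions, the spaces $\TT_m$ are pairwise distinct.

Fix $n\geq0$ and $m\geq n$. For $y\in\R/\Z$, let $R_y$ be the rotation of $V$ by the angle $2\pi y$ in the factor $\D^2$. For $x\in\T^n=(\R/\Z)^n$, consider the tube
$$j_x=j\circ(R_{x_1}\beta)\circ\dots\circ(R_{x_n}\beta)\circ\beta^{m-n}$$
of $\tau$, and the torus $T(x)=j_x(\{r=1/3\})\in\TT_m$.

\begin{lemma}\label{l:knots}
There is a continuous map $c:\TT_m\to\T^n$ such that $x\mapsto c(T(x))$ has nonzero degree.
\end{lemma}

\begin{proof}
For $n=0$ there is nothing to prove. Let $\Gamma$ be the group of isotopy classes of orientation preserving diffeomorphisms of $E_m$ which preserve the meridian up to sign. We construct homomorphisms $\pi_1\TT_m\to\Gamma\to\Z^n$.

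\smallskip\noindent\textbf{Monodromy.} By isotopy extension, a loop in $\TT_m$ based at $\Sigma_m$ determines an isotopy class of diffeomorphisms of $M$ preserving $\Sigma_m$ and its two sides. This gives an automorphism of $\pi_1(E_m\#M)=G*\pi_1M$, where $G=\pi_1E_m$. It preserves $\pi_1\Sigma_m\subset G$ and is defined up to conjugation by this subgroup.

The knot group $G$ is freely indecomposable and not cyclic. By Kurosh's theorem, its image lies in a conjugate of one of the two factors. This image contains $\pi_1\Sigma_m$, so it lies in $G$. The same holds for the inverse automorphism. We thus obtain an outer automorphism of $G$ preserving the peripheral structure. By Waldhausen's theorem \cite{Wa}, it comes from a unique isotopy class of diffeomorphisms of $E_m$. This class belongs to $\Gamma$, since the orientation of $\Sigma_m$ and the meridian up to sign are preserved.

Along the $i$-th coordinate circle of $\T^n$, the tube $j_x$ moves by one full rotation of $V_{i-1}$. Damping this rotation in a collar of $\Sigma_{i-1}$, we see that the corresponding element of $\Gamma$ is the Dehn twist along $\Sigma_{i-1}$ in the direction of its meridian, or its inverse.

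\smallskip\noindent\textbf{The subgroup of twists.} In the mapping class group of a Haken manifold with incompressible boundary, the Dehn twists along essential annuli and tori generate a subgroup of finite index (Johannson \cite[\S27]{Jo}). The manifold $E_m$ has no essential annulus, and its essential tori are the $\Sigma_i$, $i<m$. So the twists along these tori generate a subgroup $\Lambda\subset\Gamma$ of finite index $N$.

The natural surjection $\bigoplus_{i<m}H_1(\Sigma_i;\Z)\to\Lambda$ is injective. Indeed, let $G_0,\dots,G_m$ be the fundamental groups of the successive pieces. Each has trivial centre and fixes a single vertex of the Bass--Serre tree, so its centralizer in $G$ is trivial. The product of the twists associated with $a_0,\dots,a_{m-1}$ acts as the identity on $G_0$, and as conjugation by $a_0\cdots a_{i-1}$ on $G_i$. If it is inner, it is therefore trivial, and all the $a_i$ are trivial.

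Moreover, $\Lambda$ is central in $\Gamma$. An element of $\Gamma$ can be isotoped so as to preserve each $\Sigma_i$, and it extends to an orientation preserving homeomorphism of $\Ss^3$ preserving each $V_i$. So it acts on each $H_1(\Sigma_i;\Z)$ by $\pm1$. The sign does not depend on $i$, because $V_{i+1}$ winds three times in $V_i$. It is positive because the core of $V_0$ is not invertible. Hence this element commutes with all the twists.

\smallskip\noindent\textbf{Conclusion.} Since $\Lambda$ is central of index $N$, the transfer is a homomorphism $\Gamma\to\Lambda$ which restricts to multiplication by $N$ on $\Lambda$. Compose it with the meridian coordinates on $H_1(\Sigma_0;\Z),\dots,H_1(\Sigma_{n-1};\Z)$. We get a homomorphism $\pi_1\TT_m\to\Z^n$ sending the $i$-th coordinate loop to $\pm N$ times the $i$-th basis vector. The space $\TT_m$ is a metrizable Fr\'echet manifold, so it has the homotopy type of a CW complex, and this homomorphism is induced by a map $c:\TT_m\to\T^n$. The degree of $x\mapsto c(T(x))$ is $\pm N^n$.
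\end{proof}

\subsection{Proof of Theorem \ref{t:B}}

Let $n=k-1$. For each $m\geq n$, denote by $\Omega_m$ the invariant of Section \ref{s:count} associated with $\TT_m$ and with the map $c$ of Lemma \ref{l:knots}. On $K=\T^n\times\R/\Z$, define a family $\Phi_m:K\to\FF(M)$ as follows: $\Phi_m(x,s)$ is obtained from $\tau$ by inserting $\ell_s$ in the tube $j_x$.

\smallskip\noindent\textbf{Computation of the invariants.} The separating compact leaves of $\tau$ are disjoint from $j(V)$. By Section \ref{ss:loop}, the separating compact leaves of $\Phi_m(x,s)$ are those of $\tau$ together with, for $s\in[1/3,2/3]$, the two new tori in $j_x(V)$. The first of these is $T(x)\in\TT_m$. The second belongs to no $\TT_{m'}$, since its negative side is not a solid torus.

We can therefore apply Lemma \ref{l:compute}. For $\TT_{m'}$ with $m'\neq m$, the set $\ZZ'$ is empty, so $\Omega_{m'}(\Phi_m)=0$. For $\TT_m$, we have
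$$\ZZ'=\{((x,s),T(x)):\ x\in\T^n,\ s\in[1/3,2/3]\},\qquad\bar c(x,s)=c(T(x)).$$
The function $\Theta$ is zero for $s\notin[1/3,2/3]$. Otherwise it is the difference between the slopes of the two classes \eqref{e:twoslopes}. So it depends only on $s$, and as a function of $s$ it has degree $\pm2$. By Lemmas \ref{l:compute} and \ref{l:knots}, $\Omega_m(\Phi_m)$ is a nonzero element of $H^k(K;\Z)=\Z$.

\smallskip\noindent\textbf{From tori to spheres.} The map $\Phi_m$ is constant, equal to $\tau$, on $\T^n\times\{0\}$. So it factors through
$$\bar K=K/(\T^n\times\{0\})=\Ss^1\wedge\T^n_+,$$
where $\T^n_+$ is $\T^n$ with a disjoint base point. Since $\Ss^1\wedge\Ss^1_+\simeq\Ss^2\vee\Ss^1$, the space $\bar K$ is homotopy equivalent to a wedge of spheres, exactly one of which has dimension $k$. The quotient map $K\to\bar K$ and the inclusion of this sphere both induce isomorphisms on $H^k$. Restricting to this sphere, we obtain $\lambda_m\in\pi_k(\FF(M),\tau)$ such that
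$$\Omega_{m'}(\lambda_m)\neq0\quad\text{if and only if}\quad m'=m.$$
Hence, for every $\ell\geq1$, the image of $(\Omega_n,\dots,\Omega_{n+\ell-1}):\pi_k(\FF(M),\tau)\to\Z^\ell$ has rank $\ell$.

\smallskip\noindent\textbf{The kernel of $\iota_*$.} As $M$ is parallelizable, $\PP(M)$ is weakly equivalent to the space of continuous maps from $M$ to $\Ss^2$. Restrict such maps to the successive skeleta of $M$. The resulting fibrations show that $\pi_k(\PP(M),\tau)$ is obtained by finitely many extensions from subquotients of finite sums of the groups $\pi_{k+i}(\Ss^2)$, $0\leq i\leq3$. These are finitely generated abelian groups, by Serre's theorem. So $\pi_k(\PP(M),\tau)$ is polycyclic. Let $h$ be its Hirsch length.

The quotient of the image of $\pi_k(\FF(M),\tau)$ in $\Z^\ell$ by the image of $\ker\iota_*$ is a subquotient of $\pi_k(\PP(M),\tau)$, so it has rank at most $h$. Thus $\ker\iota_*$ maps onto a free abelian group of rank at least $\ell-h$. Since $\ell$ is arbitrary, the theorem follows.\qed

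\end{document}
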